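\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\usepackage{bbm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbbm{k}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\chr}{char}

\title[Large Artin Functions]{Polynomial Equations with Large Artin Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Artin showed that each system $F$ of polynomial equations in power series of $x_1,\ldots,x_n$ has a function $\beta_F$ such that every solution to order $\beta_F(i)$ agrees to order $i$ with an exact solution. Pfister and Popescu extended this to equations with power series coefficients. Over any field, we construct a polynomial equation with $n=5\ell+2$ and $\beta_F(i)>2\uparrow^{\ell}i$. Thus every primitive recursive growth rate is exceeded, and over $\mathbb{C}$ no faster growth is possible. With power series coefficients, $\beta_F$ can exceed any prescribed function when $n=7$. To our knowledge, the best earlier lower bound was quadratic in both settings.
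\end{abstract}

\section{Introduction}

Let $R=\kk[[x_1,\ldots,x_n]]$ be a power series ring over a field $\kk$, with maximal ideal $\m$. A \emph{system} over $R$ is a finite set $F\subseteq R[Y_1,\ldots,Y_m]$. Its \emph{Artin function} is
$$\beta_F(i)=\min\{b\mid \text{every $\eta\in R^m$ with $F(\eta)\subseteq\m^b$ is congruent mod $\m^i$ to a solution of $F=0$}\}.$$
The strong approximation theorem says that $\beta_F(i)$ is finite. It is due to Greenberg \cite{Greenberg66} for $n=1$, to Artin \cite[Theorem 6.1]{Artin69} when $F$ has \emph{polynomial coefficients}, that is, coefficients in $\kk[x_1,\ldots,x_n]$, and to Pfister and Popescu \cite{PP75} in general. The function $\beta_F$ measures how far a formal solution has to be computed before its first terms can be trusted. How fast it can grow is the basic quantitative question of the theory; see the survey \cite{Rond18}.

For $n=1$, Greenberg's bound is linear in $i$. For linear equations, a linear bound follows from the Artin--Rees Lemma. It was conjectured that a linear bound always exists, until Rond \cite{Rond05} showed that the Artin function of $Y_1^2-Y_2^2Y_3$ is not bounded by any function of less than quadratic growth when $n\ge2$. In the other direction, there are doubly exponential bounds for certain binomial systems \cite{Rond10}, and all systems with polynomial coefficients have computable bounds \cite{BDLD79,Lascar78}. As far as we know, it has been open whether $\beta_F$ is always bounded by a polynomial. We show that it is not, and we determine how large it can be. Over any field, the Artin function of one equation with polynomial coefficients can reach level $\ell$ of the Ackermann hierarchy once $n\ge 5\ell+2$ (Theorem~\ref{ack}). Over an algebraically closed field of characteristic zero, Artin's proof gives a primitive recursive bound for each fixed $n$. So in that case the functions eventually bounded by such Artin functions are exactly those with a primitive recursive bound (Corollary~\ref{exact}).

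For equations with power series coefficients there is no restriction on the growth at all, even when $n=7$ and the coefficients converge (Theorem~\ref{any}). The construction also applies to the problem of deciding whether a system has a power series solution. Over $\mathbb{C}$ or a finite field, the computable bounds above make this problem decidable. We show that it has no primitive recursive algorithm (Theorem~\ref{decide}).

\section{Main Results}

We start from a device that McCullough \cite[Proposition 2.1]{McC24} used, extending \cite{CCMPV19} and \cite{Choe22}, to build three-generated ideals of large regularity. He stores a list $g_0,\ldots,g_d$ in one binary form $\sum g_iy^iz^{d-i}$ in two new variables, and he recovers the list by working modulo powers of $y$ and $z$. In this way a fixed number of equations replaces a list of any length. Applying the device twice gives his doubly exponential bound for prime ideals.

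We will store the successive steps of a computation in the same way, and iterate the device $\ell$ times. Two changes are needed. Our equations are not linear, so we must multiply lists entry by entry. More seriously, the system has to stay fixed while $d$ grows, so the powers $y^d$ and $z^d$ must themselves be unknowns. Prescribing the first terms of an unknown does not prevent it from being $y^d+x_1^N$ with $N$ large. We rule out such perturbations with an elliptic curve. The equation we use is a homogeneous form of the twisted curve with which Denef \cite{Denef78} defined the integers in a function field.

Fix binary forms $g,u,v,w$ and an integer $e$ as follows:
\begin{align*}
\chr\kk\ne2:&\quad g=yz(y^2-z^2),\quad e=2,\quad u=(y^2+z^2)^2,\quad v=4g,\\
&\quad w=2(y^2+z^2)(y^4-6y^2z^2+z^4);\\
\chr\kk=2:&\quad g=y^3+z^3,\quad e=3,\quad u=y^4,\quad v=z^4,\quad w=g.
\end{align*}
In both cases $g(u,v)=gw^e$. In the first case this follows from $u\pm v=(y^2\pm2yz-z^2)^2$. The form $g$ is squarefree, its degree $r$ satisfies $r(e-1)=2e$, and $re\neq 0$ in $\kk$. The quartics $u,v$ are coprime, with $u(y,0)=y^4$ and $v(y,0)=0$.

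For $d$ a power of $4$, define $\gamma_d=(u_d,v_d)$ by $\gamma_1=(y,z)$ and $\gamma_{4d}=(u(\gamma_d),v(\gamma_d))$. By induction, $u_d,v_d$ are coprime forms of degree $d$, and there is a form $w_d$ such that
$$g(u_d,v_d)=gw_d^e,\qquad u_d(y,0)=y^d,\qquad v_d(y,0)=0.$$
The \emph{initial form} of a nonzero power series is its homogeneous component of lowest degree, and $\ord$ denotes that degree.

\begin{lem}\label{rigid}
Let $U,V,W\in\kk[[t_1,\ldots,t_p,y,z]]$ satisfy $g(U,V)=g(y,z)W^e$. If the images of $U,V$ in $\kk[[y,z]]$ have initial forms $u_d,v_d$, then $U,V\in(y,z)^d$.
\end{lem}

\begin{proof}
Write $U=\sum_\alpha t^\alpha U_\alpha$ with $U_\alpha\in\kk[[y,z]]$, and similarly for $V$ and $W$. The initial form $\omega$ of $W_0$ satisfies $g(\gamma_d)=g\omega^e$, so it has degree $D=r(d-1)/e$. Put
$$\delta_\alpha=\max\{d-\ord U_\alpha,\ d-\ord V_\alpha,\ D-\ord W_\alpha\}.$$
Then $\delta_0=0$, and it suffices to show that $\delta_\alpha\le0$ for all $\alpha$. If not, choose $\alpha$ with $\delta=\delta_\alpha>0$ and $|\alpha|$ minimal. Let $u',v',w'$ be the components of $U_\alpha,V_\alpha,W_\alpha$ of degrees $d-\delta,d-\delta,D-\delta$. They are not all zero.

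Compare the coefficients of $t^\alpha$ in the equation. By minimality, the terms that do not involve $U_\alpha$, $V_\alpha$ or $W_\alpha$ have order at least $rd=r+eD$. Writing $g_y,g_z$ for the partial derivatives, the component of degree $rd-\delta$ gives
$$g_y(\gamma_d)\,u'+g_z(\gamma_d)\,v'=e\,g\,\omega^{e-1}w'.$$
Euler's formula gives $g_y(\gamma_d)\,u_d+g_z(\gamma_d)\,v_d=r\,g\,\omega^e$. Hence $g\omega^{e-1}$ divides both $g_y(\gamma_d)\Delta$ and $g_z(\gamma_d)\Delta$, where $\Delta=u_dv'-v_du'$. Since $g$ is squarefree and $r\ne0$ in $\kk$, the forms $g_y,g_z$ have no common zero in $\mathbb{P}^1$. So $g_y(\gamma_d)$ and $g_z(\gamma_d)$ are coprime, and $g\omega^{e-1}$ divides $\Delta$. But
$$\deg(g\omega^{e-1})=r+2(d-1)>2d-\delta,$$
so $\Delta=0$. As $u_d,v_d$ are coprime of degree $d>d-\delta$, this forces $u'=v'=0$. Then $w'=0$ as well, a contradiction.
\end{proof}

Say that a pair of series in $\kk[[x_1,\ldots,x_n]]$ has \emph{length} $d$ if their images in $\kk[[x_1,x_2]]$ have initial forms $\gamma_d(x_1,x_2)$. A relation $\Theta\subseteq B^p\times B^p$ on a power series ring $B$ is \emph{defined by a system} if it is a coordinate projection of the solution set of that system. We write $\Theta^N$ for the composite of $N$ copies of $\Theta$. A condition $T\in(T_1,\ldots,T_q)$, where $T$ and the $T_i$ are polynomials in the unknowns, is an equation with $q$ extra unknowns, and we use such conditions freely.

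The following is our version of McCullough's construction. At the cost of five variables, one fixed system iterates a given relation as many times as the length of an unknown pair dictates.

\begin{prop}\label{loop}
Let $B=\kk[[x_1,\ldots,x_n]]$ with $n\ge2$, let $R=B[[y_1,y_2,y_3,a,b]]$, and denote the reduction $R\to B$ by a bar. Let $\Theta\subseteq B^p\times B^p$ be defined by a system over $B$. There is a system $\Sigma$ over $R$, whose unknowns include a pair $G$ and $p$-tuples $P$ and $Q$, such that for every power $d$ of $4$:
\begin{enumerate}
\item in any solution of $\Sigma$ in which $G$ has length $d$, we have $(\overline P,\overline Q)\in\Theta^{d+1}$;
\item every $(P,Q)\in\Theta^{d+1}$ extends to a solution of $\Sigma$ with $G=\gamma_d(x_1,x_2)$.
\end{enumerate}
If the system defining $\Theta$ has polynomial coefficients, then so does $\Sigma$.
\end{prop}

\begin{proof}
We list the equations in three steps. None of them depends on $d$. In each step we find what they force when $G$ has length $d$, and we give \emph{standard values} of the unknowns for use in (2).

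\smallskip
\emph{Step 1: copying the length.} Impose $g(G)=g(x_1,x_2)W^e$. For each ordered pair $(y,z)$ of distinct variables among $y_1,y_2,y_3,a,b$, add a pair of unknowns $G_{yz}$ and an unknown $W_{yz}$, and impose
$$g(G_{yz})=g(y,z)W_{yz}^e,\qquad G_{yz}\equiv G \pmod{(x_1-y,\ x_2-z)}.$$
The standard values are $W=w_d(x_1,x_2)$, $G_{yz}=\gamma_d(y,z)$ and $W_{yz}=w_d(y,z)$.

Take any solution in which $G$ has length $d$. By Lemma~\ref{rigid} the entries of $G$ lie in $(x_1,x_2)^d$, so their initial forms in $R$ are $\gamma_d(x_1,x_2)$. Now use $x_1-y$ and $x_2-z$ as coordinates in place of $x_1$ and $x_2$. Modulo all coordinates other than $y$ and $z$, the pair $G_{yz}$ has initial forms $\gamma_d(y,z)$, so the lemma applies to it too. If $H_{yz}$ denotes the first entry of $G_{yz}$, we conclude that
\begin{equation}\label{H}
H_{yz}\in(y,z)^d\quad\text{and}\quad H_{yz}\text{ has initial form }u_d(y,z).
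\end{equation}

\emph{Step 2: powers of ideals.} Let $S=B[[y_1,y_2,y_3]]$, regarded both as a subring of $R$ and as $R/(a,b)$. Let $E_i$ be the image of $H_{y_ia}$ in $S$. By \eqref{H}, $E_i$ is a unit times $y_i^d$. Its standard value is $y_i^d$.

Let $y,z$ be two of the variables $y_1,y_2,y_3$. We use the quadric from Caviglia's example \cite[Example 4.2.1]{Caviglia04}, and consider the condition
\begin{equation}\label{power}
T\,H_{ab}\in(H_{yz},\ az-by).
\end{equation}
For the standard values it holds whenever $T\in(y,z)^d$, because
$$y^iz^{d-i}u_d(a,b)\equiv a^ib^{d-i}u_d(y,z)\pmod{az-by}.$$
Conversely, \eqref{H} and \eqref{power} force the image of $T$ in $S$ to lie in $(y,z)^d$. To see this, let $\sigma\colon R\to S[[\lambda]]$ be the substitution $a\mapsto\lambda y$, $b\mapsto\lambda z$, and let $\nu$ be the $(y,z)$-adic valuation on $S[[\lambda]]$. By \eqref{power},
$$\sigma(T)\,\sigma(H_{ab})=\sigma(T')\,\sigma(H_{yz})\quad\text{for some }T'\in R.$$
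By \eqref{H}, $\sigma(H_{ab})$ is $\lambda^d$ times a series with initial form $u_d(y,z)$, so $\nu(\sigma(H_{ab}))\le d$. Also $\nu(\sigma(H_{yz}))\ge d$, and $\lambda$ does not divide $\sigma(H_{yz})$. Therefore $\lambda^d$ divides $\sigma(T')$. The coefficient of $\lambda^i$ in any element of $\sigma(R)$ lies in $(y,z)^i$, so $\nu(\sigma(T'))\ge d$. It follows that $\nu(\sigma(T))\ge d$, and we set $\lambda=0$.

We can now require, by fixed equations, that the image of an expression in $S$ lie in $(y,z)^d$ or in $(y_i^d)$. Sums of these ideals and their products with variables are handled with extra unknowns. For instance, membership in $(y_2^{d+1})+(y_1,y_3)^{d+1}$ is expressed by
$$T\equiv y_1T_1+y_2H_{y_2a}T_2+y_3T_3\pmod{(a,b)},$$
with $T_1,T_3$ subject to \eqref{power} for $(y,z)=(y_1,y_3)$. Each such condition implies the stated membership. For the standard values, every element of the stated ideal of $S$ satisfies it.

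\smallskip
\emph{Step 3: lists.} All remaining conditions are read in $S$, which we grade by degree in $y_1,y_2,y_3$ with $B$ in degree zero. After adding unknowns, we may assume that $\Theta$ is defined by equations of degree at most two in $Y_1,\ldots,Y_m$, and that it is the projection to $(Y_1,\ldots,Y_p)$ and $(Y_{p+1},\ldots,Y_{2p})$. Homogenize these equations with an unknown $Y_0$.

For $0\le\mu\le m$ add unknowns $A_\mu\in(y_1,y_2)^d$, $A'_\mu\in(y_1,y_3)^d$ and $A''_\mu\in(y_2,y_3)^d$, subject to
$$A_\mu\equiv A'_\mu\pmod{y_2-y_3},\qquad A'_\mu\equiv A''_\mu\pmod{y_1-y_2}.$$
Their components of degree $d$ are then
\begin{equation}\label{lists}
\sum_{i=0}^dc_{\mu,i}\,y_1^iy_2^{d-i},\qquad\sum_{i=0}^dc_{\mu,i}\,y_1^iy_3^{d-i},\qquad\sum_{i=0}^dc_{\mu,i}\,y_2^iy_3^{d-i}
\end{equation}
for one common list $c_{\mu,0},\ldots,c_{\mu,d}\in B$.

For each homogenized equation $\sum q_{\mu\tau}Y_\mu Y_\tau=0$, impose
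\begin{equation}\label{product}
\sum q_{\mu\tau}A_\mu A''_\tau\in(y_2^{d+1})+(y_1,y_3)^{d+1}.
\end{equation}
The component of degree $2d$ of the left side is
$$\sum_{i,j}\Bigl(\sum q_{\mu\tau}c_{\mu,i}c_{\tau,j}\Bigr)y_1^iy_2^{d-i+j}y_3^{d-j}.$$
These monomials are distinct, and they lie in the ideal in \eqref{product} exactly when $i\ne j$. So \eqref{product} forces $(c_{0,i},\ldots,c_{m,i})$ to solve the homogenized equations for every $i$.

Next, for $(\mu,\tau)=(0,0)$ and for $(\mu,\tau)=(\mu,\mu+p)$ with $1\le\mu\le p$, impose
\begin{equation}\label{shift}
y_1A_\tau-y_2A_\mu\in(y_1^{d+1},y_2^{d+1}).
\end{equation}
The coefficient of $y_1^{i+1}y_2^{d-i}$ gives $c_{\tau,i}=c_{\mu,i+1}$ for $0\le i<d$. Finally, for $1\le\mu\le p$, impose
\begin{equation}\label{ends}
A_0\equiv E_2,\quad A_\mu\equiv P_\mu A_0\pmod{y_1},\qquad A_{\mu+p}\equiv Q_\mu A_0\pmod{y_2}.
\end{equation}
By \eqref{shift} and \eqref{ends}, all the $c_{0,i}$ are equal to one unit $\varepsilon\in B$, and we have $c_{\mu,0}=\varepsilon\overline P_\mu$ and $c_{\mu+p,d}=\varepsilon\overline Q_\mu$. The vectors $\varepsilon^{-1}(c_{1,i},\ldots,c_{m,i})$, for $0\le i\le d$, are thus solutions of the system defining $\Theta$. They form a chain of $d+1$ steps from $\overline P$ to $\overline Q$. This proves (1).

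For (2), start from such a chain, put $c_{0,i}=1$, and let $A_\mu,A'_\mu,A''_\mu$ be exactly the forms \eqref{lists}. The same computations show that \eqref{product}, \eqref{shift} and \eqref{ends} hold.
\end{proof}

The number of equations is not an issue. If $T_1,T_2$ are nonzero series, then $T_1^2$ and $x_1T_2^2$ have orders of different parity. So $T_1^2+x_1T_2^2$ vanishes only when $T_1=T_2=0$. By repeating this, any system $F$ can be replaced by one element of the ideal $(F)$ with the same solutions, and the Artin function does not decrease.

Recall Knuth's notation: $2\uparrow^0i=2i$, and $2\uparrow^{\ell+1}i$ is obtained by applying the function $x\mapsto2\uparrow^\ell x$ to $1$ a total of $i$ times. Every primitive recursive function of $i$ is eventually smaller than $2\uparrow^\ell i$ for some $\ell$. The function $\ell\mapsto2\uparrow^\ell4$ eventually exceeds every primitive recursive function.

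\begin{thm}\label{ack}
Let $\kk$ be any field, let $\ell\ge1$, and put $n=5\ell+2$. There is a polynomial $F\in\kk[x_1,\ldots,x_n][Y_1,\ldots,Y_m]$ whose Artin function over $\kk[[x_1,\ldots,x_n]]$ satisfies
$$\beta_F(i)>2\uparrow^\ell i\qquad\text{for all }i\ge2.$$
In particular, $\beta_F(i)$ can exceed $2^i$ when $n=7$, and a tower of $i$ twos when $n=12$.
\end{thm}

\begin{proof}
Define functions $h_\ell$ from powers of $4$ to powers of $4$ by $h_0(d)=4d$ and $h_{\ell+1}(d)=h_\ell^{d+1}(d)$, where the exponent denotes iteration. Induction gives $h_\ell(d)\ge2\uparrow^\ell d$. We construct relations $\Theta_\ell$ on pairs in $\kk[[x_1,\ldots,x_{5\ell+2}]]$, defined by systems with polynomial coefficients, such that for every power $d$ of $4$:
\begin{enumerate}
\item[(a)] if $(P,Q)\in\Theta_\ell$ and $P$ has length $d$, then $Q$ has length $h_\ell(d)$;
\item[(b)] $\bigl(\gamma_d(x_1,x_2),\gamma_{h_\ell(d)}(x_1,x_2)\bigr)\in\Theta_\ell$.
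\end{enumerate}
Let $\Theta_0$ be the relation $Q=\gamma_4(P)$. Given $\Theta_\ell$, apply Proposition~\ref{loop} to it and add the equations $G=P$. Let $\Theta_{\ell+1}$ be the resulting relation between $P$ and $Q$. The length of a pair is not affected by reduction modulo the five new variables. So (a) and (b) for $\Theta_{\ell+1}$ follow from parts (1) and (2) of the proposition.

Now let $F$ be the system
$$P=\gamma_4(P'),\qquad(P,Q)\in\Theta_\ell,\qquad Q_1=0.$$
Given $i\ge2$, let $d$ be the power of $4$ with $d<i\le4d$, and put $N=h_\ell(4d)$. By (b) there is a tuple $\eta$, with $P'=\gamma_d(x_1,x_2)$ and $Q_1=u_N(x_1,x_2)$, that satisfies every equation but the last. Thus $F(\eta)\subseteq\m^N$. In an exact solution congruent to $\eta$ modulo $\m^i$, the pair $P'$ would have length $d$. By (a), $Q$ would have length $N$, which contradicts $Q_1=0$. Hence $\beta_F(i)>N\ge2\uparrow^\ell i$. Finally, replace $F$ by one equation as above.
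\end{proof}

When the coefficients may be power series, one application of Proposition~\ref{loop} already gives arbitrary growth.

\begin{thm}\label{any}
Let $\kk$ be any field and let $\phi\colon\mathbb{N}\to\mathbb{N}$ be any function. There is a polynomial $F\in\kk[[x_1,\ldots,x_7]][Y_1,\ldots,Y_m]$ with $\beta_F(i)>\phi(i)$ for all $i\ge2$. If $\kk=\mathbb{C}$, its coefficients can be taken to be convergent.
\end{thm}

\begin{proof}
We may assume that $\phi$ is nondecreasing. Choose integers $0=n_0<n_1<\cdots$ with $n_{s+1}\ge n_s+\phi(4n_s)$, and put
$$\zeta_0=\sum_{s\text{ even}}x_1^{n_s},\qquad\zeta_1=\sum_{s\text{ odd}}x_1^{n_s}.$$
Define a relation $\Theta$ on $B=\kk[[x_1,x_2]]$ by $P=C+x_1Q$ and $C^2=C$. If $P=\sum p_jx_1^j$ with all $p_j\in\{0,1\}$, then $(P,Q)\in\Theta^N$ if and only if $Q=\sum_{j\ge N}p_jx_1^{j-N}$. Let $F$ consist of the system $\Sigma$ from Proposition~\ref{loop} and the equations
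$$(P-\zeta_0)(P-\zeta_1)=0,\qquad Q=0.$$
Neither $\zeta_0$ nor $\zeta_1$ is a polynomial. So by part (1) of the proposition, $F$ has no solution in which $G$ has a length.

Given $i\ge2$, let $d$ be the power of $4$ with $d<i\le4d$, and choose $s$ with $n_s\le d<n_{s+1}$. Let $P$ be whichever of $\zeta_0,\zeta_1$ contains $x_1^{n_s}$. By part (2), all equations other than $Q=0$ have a solution $\eta$ with $G=\gamma_d(x_1,x_2)$ and
$$\ord Q=n_{s+2}-(d+1)\ge n_{s+2}-n_{s+1}\ge\phi(4n_{s+1})\ge\phi(i).$$
In any tuple congruent to $\eta$ modulo $\m^i$, the pair $G$ has length $d$, so that tuple is not a solution. Hence $\beta_F(i)>\phi(i)$. Again we replace $F$ by one equation.
\end{proof}

We turn to the upper bound for polynomial coefficients. The argument is Artin's \cite[\S6]{Artin69}, and its effective character was pointed out in \cite{Lascar78}. We include it to keep track of the form of the recursion. It uses the following facts, valid over an algebraically closed field.
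\begin{itemize}
\item If $F$ consists of polynomials of degree at most $s$ in $M$ variables, then the degrees of the components of its zero set sum to at most $s^M$. Linear projections do not raise degrees \cite{Heintz83}.
\item For the same $F$, if $f$ vanishes on the zero set, then $f^{\max(3,s)^M}\in(F)$ \cite{Kollar88}.
\item A variety of degree at most $D$ is cut out by polynomials of degree at most $D$, and these generate its ideal at smooth points \cite{Heintz83,Mumford70}.
\item (Tougeron's lemma; see \cite[\S5]{Artin69}.) Let $\delta$ be an $h\times h$ minor of $(\partial f/\partial Y)$, where $f=(f_1,\ldots,f_h)$. If $f(\eta)\subseteq\delta(\eta)^2\m^j$ with $j\ge1$, then $f=0$ has a solution congruent to $\eta$ modulo $\m^j$.
\end{itemize}

\begin{prop}\label{upper}
Let $\kk$ be algebraically closed of characteristic zero. For each $n$ there is a primitive recursive function $b_n$ such that $\beta_F(s)\le b_n(s)$ whenever $F\subseteq\kk[x_1,\ldots,x_n,Y_1,\ldots,Y_m]$ has total degree at most $s$ and $m\le s$.
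\end{prop}

\begin{proof}
Take $b_0=1$, and let $n\ge1$. We construct a bound $b(s,\rho)$ that is valid when the zero set $X\subseteq\mathbb{A}^{n+m}$ of $F$ has dimension less than $\rho$. If $X$ is empty then $1\in(F)$, so we can take $b(s,0)=1$. Suppose now that $X$ is a nonempty proper subset with $\dim X\le\rho$. Let $c=c(s)\ge s$ be a sufficiently large primitive recursive function of $s$, and set
$$\kappa=b(c,\rho),\qquad s'=9(c+\kappa)^2,\qquad\beta=c+s+3\kappa+b_{n-1}(s').$$
We claim that $b(s,\rho+1)=c\beta$ works. Let $F(\eta)\subseteq\m^{c\beta}$.

For each component $Z$ of $X$, let $F_Z$ be a basis of the polynomials of degree at most $s^{n+m}$ that vanish on $Z$. From each $F_Z$ choose an element of least order at $\eta$, and apply the effective Nullstellensatz to the product of these elements. This yields a component $Z$ with $F_Z(\eta)\subseteq\m^\beta$. Since $\beta>c$, the span of $F_Z$ contains no nonzero polynomial in $x$ alone, and so $Z$ dominates $\mathbb{A}^n$. Let $h$ be the codimension of $Z$. By generic smoothness there are $f=(f_1,\ldots,f_h)$ in $F_Z$ and an $h\times h$ minor $\delta$ of $(\partial f/\partial Y)$ that does not vanish on $Z$. Then $Z$ is a component of the zero set of $f$. Choose $\theta$ vanishing on the other components but not on $Z$, with $\deg(\delta\theta)\le c$.

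If $(\delta\theta)(\eta)\in\m^\kappa$, apply the bound $b(c,\rho)$ to $F_Z\cup\{\delta\theta\}$. The solution it provides also solves $F$, and we are done.

Otherwise $\delta(\eta)$ and $\theta(\eta)$ have order less than $\kappa$. After a linear change of the $x_j$, the order of $\delta(\eta)$ is attained on the $x_n$-axis. Put $\varepsilon=x_n^{s+\kappa}\delta^2$. By Weierstrass preparation, $\varepsilon(\eta)$ is a unit times a monic polynomial $\omega\in\kk[[x_1,\ldots,x_{n-1}]][x_n]$ whose degree and order are the same number $q$, where $s+\kappa\le q\le s+3\kappa$. Write $\eta=\omega\xi+\eta^*$ with $\deg_{x_n}\eta^*<q$.

Regard the coefficients of $1,x_n,\ldots,x_n^{q-1}$ in $\omega$ and $\eta^*$ as unknowns. Form the system in $x_1,\ldots,x_{n-1}$ which says that the remainders of $f(\eta^*)$ and $\varepsilon(\eta^*)$ on division by $\omega$ are zero. Its degree and its number of unknowns are at most $s'$. Division by $\omega$ does not lower orders, so the given coefficients solve this system to order $\beta-q\ge b_{n-1}(s')$. By induction it has an exact solution $\tilde\omega,\tilde\eta^*$, congruent to $\omega,\eta^*$ modulo $\m^{q+1}$.

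Put $\tilde\eta=\tilde\omega\xi+\tilde\eta^*$. Then $\tilde\omega$ divides $f(\tilde\eta)$ and $\varepsilon(\tilde\eta)$. Both $\tilde\omega$ and $\varepsilon(\tilde\eta)$ have order $q$, so they differ by a unit. Hence $f(\tilde\eta)\subseteq\delta(\tilde\eta)^2\m^{s+\kappa}$. Tougeron's lemma gives a solution of $f=0$ congruent to $\eta$ modulo $\m^{s+\kappa}$. The polynomial $\theta$ does not vanish at this solution, so it solves $F$. This proves the claim.

The function $b(s,\rho)$ is obtained from $b_{n-1}$ and $c$ by recursion on $\rho$ with substitution in the parameter $s$. It is therefore primitive recursive, and we take $b_n(s)=b(s,n+s+1)$.
\end{proof}

Since $\beta_F$ is nondecreasing, Theorem~\ref{ack} and Proposition~\ref{upper} combine as follows.

\begin{cor}\label{exact}
Let $\kk$ be algebraically closed of characteristic zero. A function $\phi\colon\mathbb{N}\to\mathbb{N}$ is eventually bounded by the Artin function of some system with polynomial coefficients if and only if it is bounded by a primitive recursive function.
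\end{cor}

The systems in Theorem~\ref{ack} have integer coefficients and can be written down primitive recursively in $\ell$. Thus no bound on $\beta_F(4)$ in terms of $n$, $m$ and the degree of $F$ is primitive recursive. The same obstruction applies to every algorithm for the solvability problem, whether or not it uses approximation.

\begin{thm}\label{decide}
Fix any field $\kk$. No primitive recursive algorithm decides, given $n$ and a system with coefficients in $\mathbb{Z}[x_1,\ldots,x_n]$, whether the system has a solution in $\kk[[x_1,\ldots,x_n]]$.
\end{thm}

\begin{proof}
List all counter machines primitive recursively as $M_0,M_1,\ldots$, with each machine occurring infinitely often. Work over $B=\kk[[x_1,\ldots,x_{5\ell+2}]]$, and encode a configuration of $M_\ell$ by the tuple of powers of $x_1$ whose exponents are its state and its counters. An increment, a decrement and a successful zero test are expressed by $C'=x_1C$, by $C=x_1C'$ and by $C=C'=1$, respectively. Since $B$ is a domain, a finite disjunction of systems is again a system. So there is a relation $\Theta$, defined by a system, that relates each encoded configuration to its successor and to nothing else. We let a halting configuration be its own successor.

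Apply Proposition~\ref{loop} to $\Theta$. Add equations saying that $P$ encodes the initial configuration on input $\ell$, and that the state in $Q$ is the halting state. Add also the system defining $\Theta_\ell$, with input $\gamma_4(x_1,x_2)$ and output $G$. By (a) in the proof of Theorem~\ref{ack}, applied after reduction to $B$, the pair $G$ has length $h_\ell(4)$ in every solution. By (b) and Proposition~\ref{loop}, the resulting system $F_\ell$ is solvable if and only if $M_\ell$ halts on input $\ell$ within $h_\ell(4)+1$ steps.

The map $\ell\mapsto F_\ell$ is primitive recursive. If the algorithm existed, some counter machine $M$ would halt on input $\ell$ exactly when $F_\ell$ is unsolvable, and it would do so within a primitive recursive number of steps. For large $\ell$ this number is less than $2\uparrow^\ell4\le h_\ell(4)$. Choosing such an $\ell$ with $M_\ell=M$ gives a contradiction.
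\end{proof}

We have not tried to minimize the number of variables. Our results do not decide whether Artin functions are polynomially bounded for $2\le n\le6$, and the case $n=2$ seems particularly interesting.

\end{document}
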